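\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\introheading}[1]{\par\medskip\textbf{#1}\enspace\ignorespaces}

\begin{document}
\title{Asymptotic neutrality and dynamical ionization bounds\\ for time-dependent atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Asymptotic neutrality is proved for spherically symmetric solutions of the time-dependent reduced Hartree--Fock equation with nuclear charge $Z$. For any initial particle number and energy, the charge in a fixed ball is at most $Z+CZ^{7/9}$, up to an error that vanishes in time average. Without the Pauli principle the bound is $7Z/5$. The proof uses a virial multiplier whose radii are selected by the density of the solution. Without symmetry, the Hartree bound $4Z$ of Lenzmann and Lewin is lowered to $2Z$, and the $N$-electron Hamiltonian is shown to have no eigenvalue, embedded or not, when $N\ge2Z+2\sqrt Z+1$.
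\end{abstract}

\tableofcontents

\section{Introduction}

A nucleus of charge $Z$ is observed to bind at most one or two electrons more than $Z$. The ionization problem asks for a derivation of this fact from quantum mechanics. Most rigorous work concerns ground states, where one can remove an electron and compare energies.

The same question arises for an atom in motion. Start with an arbitrary number of electrons in an arbitrary state, and wait. The excess should be expelled, so the charge left near the nucleus should obey a bound that forgets the initial state. No comparison of energies is available here. The expelled electrons carry away an unknown amount of energy, and the remaining ones need not approach a ground state. Lenzmann and Lewin \cite{LL} introduced this dynamical problem. They bounded the time-averaged charge in any ball by $4Z$ in Hartree theory, by $2Z$ for radial solutions, and by $4Z+1$ for the many-body Schr\"odinger equation.

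Fix $Z>0$. The mean-field equation for a family of orbitals $u=(u_j)\in H^1(\R^3;\ell^2)$ is
\begin{equation}\label{eq:rhf}
 i\partial_tu_j=-\Delta u_j+Wu_j,\qquad
 W=-\frac Z{|x|}+\rho*\frac1{|x|},\qquad \rho=\sum_j|u_j|^2 .
\end{equation}
Put $\gamma=\sum_j|u_j\rangle\langle u_j|$. One orbital gives the Hartree equation. The Pauli principle with $q$ spin states is the constraint $0\le\gamma\le q$, under which \eqref{eq:rhf} is the time-dependent reduced Hartree--Fock equation. A solution is \emph{spherically symmetric} if $\gamma(0)$ commutes with rotations. Its orbitals may have any angular momenta.

\introheading{The neutrality threshold.}
Write $B_r$ for the ball of radius $r$ about the nucleus and $a_+=\max(a,0)$. The main result is that moving fermionic atoms are neutral to leading order.

\begin{theorem}[Dynamical asymptotic neutrality]\label{thm:main}
For each $q\ge1$ there is $C_q$ with the following property. Let $Z\ge1$, and let $u$ be a spherically symmetric $H^1$ solution of \eqref{eq:rhf} with $0\le\gamma(0)\le q$. Then, for every $r_*>0$,
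\[
 \lim_{T\to\infty}\frac1T\int_0^T
 \Bigl(\int_{B_{r_*}}\rho(t,x)\dd x-Z-C_qZ^{7/9}\Bigr)_+\dd t=0 .
\]
\end{theorem}

The coefficient of $Z$ is optimal, since neutral spherically symmetric stationary states exist \cite{Sol91}. Bosonic atoms are not asymptotically neutral \cite{BL}. For them the same multiplier gives the following bound.

\begin{theorem}[The bound without exclusion]\label{thm:boson}
For every $Z>0$, every spherically symmetric $H^1$ solution of \eqref{eq:rhf}, and every $r_*>0$,
\[
 \lim_{T\to\infty}\frac1T\int_0^T
 \Bigl(\int_{B_{r_*}}\rho(t,x)\dd x-\frac75Z\Bigr)_+\dd t=0 .
\]
\end{theorem}

The third result requires no symmetry. It also covers the Hamiltonian
\[
 H_N=\sum_{i=1}^N\Bigl(-\Delta_{x_i}-\frac Z{|x_i|}\Bigr)
     +\sum_{i<j}\frac1{|x_i-x_j|}
\]
on all of $L^2(\R^{3N})$, and hence for every statistics. Set
\begin{equation}\label{eq:BZ}
 \beta_Z=\min_{0<a<1}\Bigl(\frac{2Z}a+\frac1{1-a^2}\Bigr)<2Z+2\sqrt Z+1 .
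\end{equation}
The inequality follows by taking $1/a=1+1/(2\sqrt Z)$.

\begin{theorem}[Bounds without symmetry]\label{thm:nonradial}
Let $Z,r_*>0$.
\begin{enumerate}
\item[(i)] Every $H^1$ solution of \eqref{eq:rhf} satisfies
\[
 \limsup_{T\to\infty}\frac1T\int_0^T\!\!\int_{B_{r_*}}\rho\dd x\dd t\le2Z .
\]
\item[(ii)] If $\Psi(t)=e^{-itH_N}\Psi_0$ with $\Psi_0\in H^1(\R^{3N})$ and $\|\Psi_0\|_2=1$, then
\[
 \limsup_{T\to\infty}\frac1T\int_0^T
 \Bigl\langle\Psi(t),\sum_i1_{B_{r_*}}(x_i)\Psi(t)\Bigr\rangle\dd t\le\beta_Z .
\]
In particular, $H_N$ has no eigenvalue if $N\ge2Z+2\sqrt Z+1$.
\end{enumerate}
\end{theorem}

\introheading{Why this result matters.}
Theorem~\ref{thm:main} settles the leading order of the dynamical ionization problem for spherically symmetric reduced Hartree--Fock atoms. It uses no minimality, so it also bounds the particle number of every excited stationary state in this class. Theorem~\ref{thm:nonradial} removes the symmetry assumption from the $2Z$ bound of \cite{LL}. It also extends the leading coefficient of Lieb's ground-state bound $N<2Z+1$ to all eigenvalues. The bounds of \cite{LL} are the best earlier dynamical bounds known to us.

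The theorems do not settle every form of the problem. The exponent $7/9$ is not claimed to be sharp. The sharp constant in Theorem~\ref{thm:boson} is not determined: stationary solutions show that it is at least the Hartree constant, numerically $1.21$ \cite{Bau}. Neutrality without symmetry, or for the many-body flow, is not proved here.

\introheading{The new estimates.}
A virial multiplier detects neutrality only if it concentrates on the outermost electrons. Their position changes with time and is not known in advance. Three estimates address this difficulty and the loss of symmetry.

\introheading{1. Selecting the radii from the density.}
The starting point is an idea in the work of Chung and Han on the energy-critical Hartree equation \cite{CH}, which also appears in the work of Su and Zhao \cite{SZ}. They define the localization radius of a Morawetz action by an equation for the density of the solution. The continuity equation then turns the motion of the radius into a square, and no bound on its speed is needed.

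We select one radius for each value of the exterior charge and superpose the corresponding cutoffs. Their motion produces a negative multiple of the squared current. Together with the stress, this term forms a Gram determinant. The Coulomb force becomes an explicit one-dimensional integral, however the radii move.

\introheading{2. Controlling the quantum pressure independently of the mass.}
The multiplier is $r^2s^{-k}$, where $s$ is the charge outside radius $r$. It leads to the threshold $(2-k)Z$. Since $s$ is only as smooth as the solution, the term containing three derivatives of the multiplier is a serious error. An exact identity shows that the whole kinetic contribution is nonnegative for $k=3/5$. As $k\uparrow1$, one negative cubic term remains. The Pauli principle absorbs it when $(1-k)^3Z^{2/3}$ is large.

\introheading{3. Replacing a pointwise bound by positive definiteness.}
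Without symmetry we take $k=0$. The repulsion is then described by a kernel whose pointwise minimum is $1/2$ and whose spherical mean is $1$. This accounts for the factor of two between the general and radial bounds of \cite{LL}. We show that the kernel minus its mean is positive definite. An explicit bounded minorant extends this positivity to point charges.

\introheading{Related virial methods.}
The weight $r^2/(1+r^2/R^2)$ and the virial identity of Section~\ref{sec:coulomb} come from \cite{LL}. Tao had earlier used growing virial weights to obtain bounds independent of the data for defocusing Schr\"odinger equations with a potential \cite{Tao}. A multiplier that is linear in the cumulative mass gives the one-dimensional interaction Morawetz identity \cite{PV,CGT}, in which the same Gram determinant occurs. Regularizing a kernel on the sphere by moving points inward is a classical device for discrete energies \cite{Wagner}.

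\introheading{Stationary ionization bounds.}
For many-body ground states, Lieb proved $N<2Z+1$ \cite{Lieb}. The fermionic coefficient was lowered by Nam \cite{Nam}, and further by Hundertmark, Pattakos and Schulz \cite{HPS}, who reduce a related mean-field functional to radial measures. Asymptotic neutrality is due to Lieb, Sigal, Simon and Thirring \cite{LSST}, with quantitative versions in \cite{FS,SSS}. Solovej proved $N\le Z+C$ for minimizers in reduced and full Hartree--Fock theory \cite{Sol91,Sol03}. All these results concern minimizers. For the Hartree minimizer, Theorem~\ref{thm:boson} also improves the analytic bound $1.5211Z$ of Benguria and Tubino \cite{BT}.

\introheading{Proof strategy.}
Cut off the solution at a large radius $L$, let $M(t)$ be its remaining charge, and flatten the factor $r^2$ at a radius $R\ll L$. The resulting action $\mathcal P$ is bounded in time. When $M(t)\ge Z$ it satisfies
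\[
 \mathcal P'(t)\ge\frac{2M^{1-k}}{(1-k)(2-k)}\bigl(M-(2-k)Z\bigr)-\text{errors}.
\]
The main error is the charge between the two scales. It is small in time average for at least one of many disjoint pairs of scales. Since $M$ varies slowly, we may multiply the action by $(M-(2-k)Z)_+$ and average in time.

\introheading{Conventions and organization.}
Primes on functions of $(t,r)$ denote $\partial_r$, and integrals in $r$ are over $(0,\infty)$ unless indicated. Inner products are antilinear in the first entry. A constant $C$ may depend on the solution, on $Z$, and on $k$. It never depends on $t$, and its dependence on the parameters $\delta$ and $R$ is shown by subscripts. Constants written $c_q,C_q,A_q,Z_q$ depend only on $q$.

Section~\ref{sec:tools} contains the conservation laws and the exclusion estimate. Section~\ref{sec:radii} constructs the multiplier and bounds the quantum pressure. Section~\ref{sec:coulomb} proves Theorem~\ref{thm:nonradial}. Section~\ref{sec:scales} selects the scales and proves Theorems~\ref{thm:boson} and~\ref{thm:main}.

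\section{The radial conservation laws and analytic tools}\label{sec:tools}

We use the standard Cauchy theory for \eqref{eq:rhf}; see \cite{CG,Zag}. Each datum in $H^1(\R^3;\ell^2)$ has a unique solution in $C(\R;H^1)$. Its charge $\mathcal M=\Tr\gamma$ and its energy are conserved, and hence $\sup_t\|u(t)\|_{H^1}<\infty$. All orbitals evolve by the same unitary propagator, so the bound $\gamma\le q$ is preserved. Spherical symmetry is preserved by uniqueness.

\subsection{Radial densities and localization}

Let $u$ be spherically symmetric, and put $\mathcal N(t,r)=\int_{B_r}\rho$. Newton's theorem gives
\begin{equation}\label{eq:newton}
 W'=(Z-\mathcal N)/r^2 .
\end{equation}
Fix a smooth function $0\le\chi\le1$, equal to one on $[0,1]$ and zero on $[2,\infty)$. For $L\ge1$ put $\chi_L(r)=\chi(r/L)$ and
\[
 g(t,r)=r\chi_L(r)\,u(t,r\,\cdot)\in\mathcal K:=L^2(S^2;\ell^2).
\]
Define the real functions $n,J,e,\kappa$ by
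\[
 n=\|g\|_{\mathcal K}^2,\qquad n'+iJ=2\langle g,g'\rangle_{\mathcal K},\qquad
 e=\|g'\|_{\mathcal K}^2,\qquad \kappa=\|\nabla_{S^2}g\|_{\mathcal K}^2 .
\]
Then $g\in C(\R;H^1_0((0,\infty);\mathcal K))$ and
\[
 \int(e+\kappa/r^2)\dd r=\|\nabla(\chi_Lu)\|_2^2\le C .
\]
Thus $n$ is continuous, vanishes at $r=0$, and satisfies $n\le C$. The functions $n'$ and $J$ are bounded in $L^1\cap L^2$, uniformly in $t$ and $L$. Cauchy--Schwarz gives
\begin{equation}\label{eq:gram}
 4en\ge J^2+n'^2 .
\end{equation}
Write $M(t)=\int n\dd r$. Quotients by $n$ are set to zero on $\{n=0\}$, where $n'=0$ almost everywhere.

\begin{lemma}[Localized conservation laws]\label{lem:laws}
In distributions on $\R\times(0,\infty)$,
\begin{align}
 n_t+J'&=f_1,\label{eq:continuity}\\
 J_t+(4e-n'')'&=\frac{4\kappa}{r^3}+\frac{2(\mathcal N-Z)n}{r^2}+f_2+f_3',\label{eq:momentum}
\end{align}
where $\|f_i(t)\|_{L^1}\le C/L$. Moreover $|\dd M/\dd t|\le C/L$.
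\end{lemma}

\begin{proof}
With $G=ru$, the equation for $g=\chi_LG$ is
\[
 ig_t=-g''-r^{-2}\Delta_{S^2}g+Wg+f,\qquad f=2\ch_L'G'+\chi_L''G,
\]
where $\ch_L'$ stands for $\chi_L'$, and $\|f\|_{L^2(\dd r;\mathcal K)}\le C/L$. Differentiate $n$ and $J$, and use \eqref{eq:newton} together with
\[
 n'''-4e'=2\re\bigl(\langle g,g'''\rangle-\langle g',g''\rangle\bigr).
\]
This gives \eqref{eq:continuity}--\eqref{eq:momentum} with
\[
 f_1=2\im\langle g,f\rangle,\qquad f_2=4\re\langle f,g'\rangle,\qquad f_3=-2\re\langle g,f\rangle .
\]
To justify the computation, project on one orbital and one spherical harmonic. The resulting scalar equation has a potential that is Lipschitz on compact subsets of $(0,\infty)$. Mollify it in $r$, pass to the limit in $H^1_{\rm loc}$, and sum the components by dominated convergence. Finally, the charge identity for $\chi_Lu$ gives $\dd M/\dd t=\int f_1\dd r$.
\end{proof}

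\subsection{The exclusion principle on a ball}

The virial identity will control a weighted kinetic energy. The following bound for it needs no boundary condition.

\begin{lemma}[Weighted exclusion estimate]\label{lem:pauli}
Assume $0\le\gamma\le q$. If $r_0>0$ and $m=\int_0^{r_0}n\dd r\ge2q$, then
\[
 \int_0^{r_0}\Bigl(re+\frac\kappa r\Bigr)\dd r\ge c_q\,\frac{m^{5/3}}{r_0}.
\]
\end{lemma}

\begin{proof}
On $(0,r_0)$ we have $r_0(re+\kappa/r)\ge r(r_0-r)e+\kappa$. The right side is the energy density of
\[
 -\partial_r\,r(r_0-r)\,\partial_r-\Delta_{S^2}\quad\text{on }L^2((0,r_0)\times S^2).
\]
Its eigenfunctions are products of Legendre polynomials and spherical harmonics, with eigenvalues $i(i+1)+\ell(\ell+1)$. For an integer $p\ge1$, exactly $p^3$ of them have $i,\ell<p$. All the others have eigenvalue at least $p^2$.

The restriction of $\sum_j|g_j\rangle\langle g_j|$ to this space lies between $0$ and $q$ and has trace $m$. Therefore
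\[
 r_0\int_0^{r_0}(re+\kappa/r)\dd r\ge p^2(m-qp^3).
\]
Take $p=\lfloor(m/2q)^{1/3}\rfloor$.
\end{proof}

\section{The selected radii and their evolution}\label{sec:radii}

This section derives a virial inequality at fixed localization parameters. For $R\ge1$ put
\begin{equation}\label{eq:weight}
 \theta(r)=\frac1{1+r^2/R^2},\qquad h(r)=r^2\theta(r).
\end{equation}
Then $h'=2r\theta^2$ and $|h'''|\le C/R$. Given $0<k<1$ and $0<\delta\le1$, define
\[
 s(t,r)=\delta+\int_r^\infty n(t,r')\dd r',\qquad b=h\,s^{-k},\qquad
 \mathcal P(t)=\int bJ\dd r .
\]
For $0<\sigma<M(t)$, let $r_\sigma(t)$ be a radius outside which the charge is $\sigma$. Then
\[
 s^{-k}=(M+\delta)^{-k}+k\int_0^M(\sigma+\delta)^{-k-1}\,1_{\{r>r_\sigma(t)\}}\dd\sigma .
\]
Thus $b$ is a superposition of cutoffs at radii selected by the solution. These radii may jump. Only $s$ is differentiated below.

\subsection{The balance for the moving multiplier}

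\begin{proposition}[The virial balance]\label{prop:balance}
The function $\mathcal P$ is locally Lipschitz and $|\mathcal P|\le C_{\delta,R}$. For almost every $t$,
\begin{equation}\label{eq:balance}
 \frac{\dd\mathcal P}{\dd t}\ge\mathcal Q+4\int\frac{b\kappa}{r^3}\dd r
 +2\int\theta s^{-k}(\mathcal N-Z)n\dd r-\frac{C_{\delta,R}}L,
\end{equation}
where
\[
 \mathcal Q=\int\bigl(4b'e-khs^{-k-1}J^2+b''n'\bigr)\dd r .
\]
\end{proposition}

\begin{proof}
We have $s'=-n$, and \eqref{eq:continuity} gives $s_t=J+\int_r^\infty f_1$. Hence
\[
 b'=h's^{-k}+khs^{-k-1}n,\qquad
 b_t=-khs^{-k-1}\Bigl(J+\int_r^\infty f_1\Bigr).
\]
In particular $|b|+|b'|\le C_{\delta,R}$, the function $b'$ is continuous, and $b_t,b''\in L^\infty_tL^2_{\rm loc}$.

These bounds allow $b$, multiplied by a test function of time, to be used in \eqref{eq:momentum}. Indeed, all densities vanish for $r\ge2L$. Away from the origin we mollify $b$, using $J,n'\in L^\infty_tL^2$ and $e\in C_tL^1$. Near the origin we insert a cutoff $\zeta(r/\epsilon)$. Uniformly in $\epsilon$,
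\[
 b\zeta=O(r^2),\qquad (b\zeta)'=O(r),\qquad (b\zeta)''=O(1+|n'|),
\]
so dominated convergence removes it. We obtain
\[
 \frac{\dd\mathcal P}{\dd t}=\int\Bigl(b_tJ+4b'e+b''n'+\frac{4b\kappa}{r^3}
 +\frac{2b(\mathcal N-Z)n}{r^2}+bf_2-b'f_3\Bigr)\dd r .
\]
The terms containing $f_1,f_2,f_3$ are bounded by $C_{\delta,R}/L$.
\end{proof}

The term with $J^2$ is the entire cost of moving the radii. The next lemma absorbs it and computes what is left.

\subsection{The quantum pressure}

Put
\[
 y=n/s,\qquad w=s^{1-k}.
\]
Then $y$ is a compactly supported $H^1$ function with $y(0)=0$, and
\begin{equation}\label{eq:yw}
 n'=s(y'-y^2),\qquad w'=-(1-k)yw .
\end{equation}

\begin{lemma}[The pressure inequality]\label{lem:pressure}
For $0<k<1$,
\begin{equation}\label{eq:pressure}
\begin{split}
 \mathcal Q\ge{}&\int s^{-k}h'\Bigl(4e-\frac{n'^2}n\Bigr)\dd r
 +\int wh'\,\frac{(y'+(2k-1)y^2)^2}y\dd r\\
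 &+\frac{2k(3-5k)}3\int wh'y^3\dd r+\frac{k^2(1-k)}3\int why^4\dd r-\frac{C_\delta}R .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:gram},
\[
 4b'e-khs^{-k-1}J^2=4h's^{-k}e+khs^{-k-1}(4en-J^2)
 \ge4h's^{-k}e+khs^{-k-1}n'^2 .
\]
Thus $\mathcal Q$ is at least the first integral in \eqref{eq:pressure} plus $\int\mathcal I\dd r$, where
\[
 \mathcal I=h's^{-k}n'^2/n+khs^{-k-1}n'^2+b''n' .
\]
Since $b'=s^{-k}(h'+khy)$, we have
\[
 b''=s^{-k}\bigl(h''+2kh'y+k^2hy^2+khy'\bigr).
\]
Substituting \eqref{eq:yw} and collecting the derivatives of $h$ gives
\[
\begin{split}
 \mathcal I/w={}&h''(y'-y^2)+h'\Bigl(\frac{y'^2}y-2(1-k)yy'+(1-2k)y^3\Bigr)\\
 &+h\bigl(2ky'^2+(k^2-3k)y^2y'+k(1-k)y^4\bigr).
\end{split}
\]
Set $\nu=(k^2-3k)/3$ and
\[
 \mathcal B=w\bigl(h''y-kh'y^2+\nu hy^3\bigr).
\]
This function vanishes at $r=0$ and for $r\ge2L$. By \eqref{eq:yw},
\[
\begin{split}
 \mathcal B'/w={}&h'''y+h''(y'-y^2)+h'\bigl(-2kyy'+(k(1-k)+\nu)y^3\bigr)\\
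 &+h\bigl(3\nu y^2y'-(1-k)\nu y^4\bigr).
\end{split}
\]
Subtraction yields
\[
\begin{split}
 (\mathcal I-\mathcal B')/w={}&-h'''y
 +h'\Bigl(\frac{y'^2}y+2(2k-1)yy'+\bigl(1-2k+\tfrac23k^2\bigr)y^3\Bigr)\\
 &+h\Bigl(2ky'^2+\frac{k^2(1-k)}3y^4\Bigr).
\end{split}
\]
Complete the square in the coefficient of $h'$, using
\[
 1-2k+\tfrac23k^2-(2k-1)^2=\tfrac23k(3-5k).
\]
Discard $2khwy'^2$. Finally,
$\int w|h'''|y\dd r=\int s^{-k}|h'''|n\dd r\le C_\delta/R$.
\end{proof}

\subsection{Absorption by the exclusion principle}

For $k>3/5$ the cubic term in \eqref{eq:pressure} is negative. We divide it at the radius enclosing a small fixed fraction of the charge. The inner part is absorbed by the radial kinetic energy. The outer part is absorbed by the quartic term and Lemma~\ref{lem:pauli}.

\begin{proposition}[Kinetic coercivity]\label{prop:coercive}
There are $A_q,Z_q\ge1$ such that the following holds. Assume either
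\begin{enumerate}
\item[(a)] $k=3/5$; or
\item[(b)] $0\le\gamma\le q$, $Z\ge Z_q$, and $k=1-A_qZ^{-2/9}$.
\end{enumerate}
Then, at every time with $M(t)\ge Z$,
\begin{equation}\label{eq:coercive}
 \mathcal Q+4\int\frac{b\kappa}{r^3}\dd r\ge-\frac{C_\delta}R .
\end{equation}
\end{proposition}

\begin{proof}
In case (a), every integral in \eqref{eq:pressure} is nonnegative or has coefficient zero.

In case (b), put $\varepsilon=1-k$. Once $A_q$ is fixed, we take $Z_q$ so large that $\varepsilon\le1/4$ and $10^{-4}Z\ge2q$. Write
\[
 S=M+\delta\le2M,\qquad D=\int\theta^2\Bigl(re+\frac\kappa r\Bigr)\dd r .
\]
The inequality $(y'-y^2)^2\le2(y'+(2k-1)y^2)^2+8y^4$ gives
\[
 w\,\frac{(y'+(2k-1)y^2)^2}y\ge\frac12s^{-k}\frac{n'^2}n-4wy^3 .
\]
Insert this in \eqref{eq:pressure}. Use $n'^2/n\le4e$, $s\le S$, $h'=2r\theta^2$ and $h\ge r^2\theta^2$. Since $|2k(3-5k)/3|\le2$ and $k^2/3\ge1/6$, we obtain
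\begin{equation}\label{eq:before}
 \mathcal Q+4\int\frac{b\kappa}{r^3}\dd r
 \ge4S^{-k}D+\int w\Bigl(\frac\varepsilon6hy^4-6h'y^3\Bigr)\dd r-\frac{C_\delta}R .
\end{equation}
Choose $r_0$ with $\int_0^{r_0}n\dd r=\eta M$, where $\eta=10^{-4}$.

\emph{The inner region.} Since $|n'|\le2\sqrt{ne}$ and $r^{1/2}|\theta'|\le CR^{-1/2}$,
\[
 \theta(r)n(r)\le\int_r^\infty(\theta|n'|+|\theta'|n)\dd r'
 \le r^{-1/2}\bigl(2\sqrt{MD}+CR^{-1/2}\bigr).
\]
Hence $r\theta^2n^2\le8MD+C/R$. For $r\le r_0$ we have $s\ge S/4$. Therefore
\begin{equation}\label{eq:inner}
\begin{split}
 6\int_0^{r_0}wh'y^3\dd r&=12\int_0^{r_0}s^{-k-2}r\theta^2n^3\dd r\\
 &\le12\cdot4^3\,S^{-k-2}\,\eta M\,(8MD+C/R)\le S^{-k}D+C/R .
\end{split}
\end{equation}

\emph{The outer region.} Write $h'y^3=(hy^4)^{2/3}(h'^3h^{-2}y)^{1/3}$, and note that $h'^3h^{-2}\le8/r$. Young's inequality gives
\[
 6h'y^3-\frac\varepsilon6hy^4\le C_0\,\varepsilon^{-2}\,\frac yr
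\]
with an absolute constant $C_0$. By \eqref{eq:yw}, $\int wy\dd r\le S^\varepsilon/\varepsilon$. Thus
\begin{equation}\label{eq:outer}
 \int_{r_0}^\infty w\Bigl(6h'y^3-\frac\varepsilon6hy^4\Bigr)\dd r
 \le C_0\,\frac{S^\varepsilon}{\varepsilon^3r_0}.
\end{equation}
If $r_0\ge R$, the right side is at most $C/R$. If $r_0<R$, then $\theta\ge1/2$ on $(0,r_0)$, and Lemma~\ref{lem:pauli} gives
\[
 S^{-k}D\ge c_q\,S^{-k}\frac{M^{5/3}}{r_0}\ge c_q'\,\frac{S^\varepsilon Z^{2/3}}{r_0},
\]
with $c_q'>0$ depending only on $q$. Since $\varepsilon^3Z^{2/3}=A_q^3$, the right side of \eqref{eq:outer} is then at most $S^{-k}D$, provided $A_q^3\ge C_0/c_q'$. Combining \eqref{eq:before}--\eqref{eq:outer} proves \eqref{eq:coercive}.
\end{proof}

The constants $A_q$ and $Z_q$ do not depend on the total charge or on the energy of the solution.

\section{Coulomb coercivity without symmetry}\label{sec:coulomb}

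We now use the fixed vector field $X(x)=h(|x|)\,x/|x|$, with $h$ and $\theta$ as in \eqref{eq:weight}. For $x\ne x'$ put
\[
 K^R(x,x')=\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^3},\qquad
 K(x,x')=\frac{(|x|x-|x'|x')\cdot(x-x')}{|x-x'|^3}.
\]
Write $r=|x|$ and $r'=|x'|$, and let $\mu$ be the cosine of the angle between $x$ and $x'$. Direct expansion gives
\begin{equation}\label{eq:truncation}
 K^R-\theta(r)\theta(r')K
 =\theta(r)\theta(r')\,\frac{r^2r'^2}{R^2}\,\frac{(r+r')(1-\mu)}{|x-x'|^3}\ge0 .
\end{equation}

\subsection{A positive definite minorant}

\begin{lemma}[The repulsion kernel]\label{lem:kernel}
For each $0<a<1$ there is a bounded continuous kernel $K_a$ on $(\R^3\setminus\{0\})^2$ such that $K_a-1$ is positive definite and
\[
 K_a(x,x)=\frac1{1-a^2},\qquad K(x,x')\ge aK_a(x,x')\quad(x\ne x').
\]
\end{lemma}

\begin{proof}
Let $\tau=\min(r,r')/\max(r,r')$, and let $P_\ell$ denote the Legendre polynomials. Since
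$K=-(r^2\partial_r+r'^2\partial_{r'})|x-x'|^{-1}$, the multipole expansion gives, for $\tau<1$,
\[
 K=\sum_{\ell\ge0}c_\ell(\tau)P_\ell(\mu),\qquad
 c_\ell(\tau)=(\ell+1)\tau^\ell-\ell\tau^{\ell+1}=\tau^\ell\bigl(1+\ell(1-\tau)\bigr).
\]
Define
\[
 K_a=\sum_{\ell\ge0}a^{2\ell}c_\ell(\tau)P_\ell(\mu).
\]
The series converges uniformly because $0\le c_\ell\le1$. Since $c_\ell(1)=1$, its diagonal value is $(1-a^2)^{-1}$.

We have $c_0=1$. For $\ell\ge1$, write $\tau=e^{-|\xi|}$ with $\xi=\log r-\log r'$. The Fourier transform of $c_\ell(e^{-|\xi|})$ is
\[
 2\ell(\ell+1)\Bigl(\frac1{\ell^2+\omega^2}-\frac1{(\ell+1)^2+\omega^2}\Bigr)>0 .
\]
Thus $c_\ell(\tau)$ is positive definite in the radii. The kernel $P_\ell(\mu)$ is positive definite in the directions, by the addition theorem. Their product is positive definite, and hence so is $K_a-1$.

It remains to compare $K_a$ with $K$. Put $z=a^2\tau$ and
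\[
 \Gamma(z)=(1-2z\mu+z^2)^{-1/2},\qquad \Pi(z)=(1-z^2)\Gamma(z)^3 .
\]
Then $\Gamma=\sum z^\ell P_\ell$ and $\Pi=\sum(2\ell+1)z^\ell P_\ell$. Consequently
\[
 K_a=\Gamma+(1-\tau)z\,\partial_z\Gamma,\qquad
 \partial_a(aK_a)=\Pi+(1-\tau)z\,\partial_z\Pi .
\]
The first formula shows that $K_a\to K$ as $a\uparrow1$ whenever $x\ne x'$, including the case $\tau=1$. For the second, the inequality $(z-\mu)\Gamma^2\le1/(1+z)$ gives
\[
 \frac{\partial_z\Pi}\Pi\ge-\frac{2z}{1-z^2}-\frac3{1+z}=-\frac{3-z}{1-z^2}.
\]
Since $1-\tau\le1-z$,
\[
 \partial_a(aK_a)\ge\Pi\Bigl(1-\frac{z(3-z)}{1+z}\Bigr)=\Pi\,\frac{(1-z)^2}{1+z}\ge0 .
\]
Hence $aK_a$ increases to $K$.
\end{proof}

\subsection{The averaged charge}

We use the virial identity for $X$ on the energy space, as in \cite{LL}. Its kinetic part, for a function $v$ on $\R^3$, is
\begin{equation}\label{eq:kinetic}
 \int\Bigl(4h'e+\frac{4h\kappa}{r^3}-h'''n\Bigr)\dd r\ge-\frac CR\|v\|_2^2 .
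\end{equation}
Here $n,e,\kappa$ are formed from $g=rv$, without a cutoff, and no symmetry is needed. The potential terms are bounded on $H^1$ because $X\cdot\nabla(-Z/|x|)=Z\theta$ and $0\le K^R\le C_R/|x-x'|$.

\begin{proof}[Proof of Theorem~\ref{thm:nonradial}]
For (i), set $m(t)=\int\theta\rho\dd x$ and $\mathcal A=2\im\int\langle u,X\cdot\nabla u\rangle_{\ell^2}\dd x$. Then $|\mathcal A|\le C_R$. By \eqref{eq:kinetic} and symmetrization of the repulsive force,
\[
 \frac{\dd\mathcal A}{\dd t}\ge\iint K^R(x,x')\rho(x)\rho(x')\dd x\dd x'-2Zm-\frac CR .
\]
By \eqref{eq:truncation} and Lemma~\ref{lem:kernel}, the double integral is at least $am^2$ for every $a<1$. Hence it is at least $m^2$. Jensen's inequality shows that the mean $\bar m$ of $m$ over $[0,T]$ satisfies
\[
 \bar m^2-2Z\bar m\le C/R+C_R/T .
\]
Use $1_{B_{r_*}}\le(1+r_*^2/R^2)\theta$. Let $T\to\infty$, and then $R\to\infty$.

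For (ii), put $\theta_i=\theta(|x_i|)$ and $\Theta=\sum_i\theta_i$. The action
\[
 \mathcal A=2\im\sum_i\langle\Psi,X(x_i)\cdot\nabla_{x_i}\Psi\rangle
\]
is bounded by conservation of energy. Applying \eqref{eq:kinetic} in each variable gives
\[
 \frac{\dd\mathcal A}{\dd t}\ge
 \Bigl\langle\Psi,\Bigl(\sum_{i\ne j}K^R(x_i,x_j)-2Z\Theta\Bigr)\Psi\Bigr\rangle-\frac CR .
\]
By \eqref{eq:truncation}, Lemma~\ref{lem:kernel} and $\theta_i^2\le\theta_i$,
\[
 \sum_{i\ne j}K^R(x_i,x_j)\ge a\sum_{i\ne j}\theta_i\theta_jK_a(x_i,x_j)
 \ge a\Bigl(\Theta^2-\frac\Theta{1-a^2}\Bigr).
\]
Choose the minimizing $a$ in \eqref{eq:BZ}. The mean $\bar m$ of $\langle\Psi,\Theta\Psi\rangle$ over $[0,T]$ then satisfies
\[
 a(\bar m^2-\beta_Z\bar m)\le C/R+C_R/T ,
\]
and we conclude as before. An eigenfunction belongs to $H^2$ and has a constant density. Letting $r_*\to\infty$ gives $N\le\beta_Z$ for it.
\end{proof}

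\section{Scale selection and the trapped charge}\label{sec:scales}

We return to spherically symmetric solutions. Assume case (a) or case (b) of Proposition~\ref{prop:coercive}, and put
\[
 M_*=(2-k)Z .
\]
The selected radii make the Coulomb term explicit, except for the charge lying between the two localization scales. Denote that charge by
\[
 E_{R,L}(t)=\int_{\sqrt R\le|x|\le2L}\rho(t,x)\dd x .
\]

\begin{lemma}[The Coulomb term]\label{lem:coulomb}
There is a function $o(\delta)$, independent of $t,R,L$ and tending to zero as $\delta\downarrow0$, such that
\[
 \int\theta s^{-k}(\mathcal N-Z)n\dd r
 \ge\frac{M^{1-k}(M-M_*)}{(1-k)(2-k)}-o(\delta)-C_\delta\Bigl(\frac1R+E_{R,L}\Bigr).
\]
\end{lemma}

\begin{proof}
Since $\chi_L\le1$, we have $\mathcal N\ge\int_0^rn=M+\delta-s$. Replace $\mathcal N$ by this lower bound. Then replace $\theta$ by one, at a cost of at most $C_\delta\int(1-\theta)n\dd r$. Because $1-\theta\le1/R$ for $r\le\sqrt R$, this cost is at most $C_\delta(R^{-1}+E_{R,L})$.

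The substitution $\sigma=s-\delta$ turns the remaining integral into
\[
 \int_0^M(\sigma+\delta)^{-k}(M-\sigma-Z)\dd\sigma .
\]
As $\delta\downarrow0$, this converges uniformly for $0\le M\le\mathcal M$ to
\[
 \frac{(M-Z)M^{1-k}}{1-k}-\frac{M^{2-k}}{2-k}
 =\frac{M^{1-k}(M-M_*)}{(1-k)(2-k)} .\qedhere
\]
\end{proof}

The order of the choices now matters. We fix $\delta$ first, then finitely many pairs of scales, and only then let the time tend to infinity.

\begin{proposition}[Expulsion of the excess charge]\label{prop:expel}
For every $r_*>0$,
\[
 \lim_{T\to\infty}\frac1T\int_0^T
 \Bigl(\int_{B_{r_*}}\rho\dd x-M_*\Bigr)_+^2\dd t=0 .
\]
\end{proposition}

\begin{proof}
Put $\Omega(t)=(M(t)-M_*)_+$. By Lemma~\ref{lem:laws}, $\Omega$ is Lipschitz with constant $C/L$. Also $|\Omega\mathcal P|\le C_{\delta,R}$.

Where $\Omega>0$ we have $M\ge Z$. Combining Proposition~\ref{prop:balance}, Proposition~\ref{prop:coercive} and Lemma~\ref{lem:coulomb} gives
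\begin{equation}\label{eq:final}
 \frac{\dd}{\dd t}(\Omega\mathcal P)\ge c\,\Omega^2-C\,o(\delta)
 -C_\delta\Bigl(\frac1R+E_{R,L}\Bigr)-\frac{C_{\delta,R}}L ,
\end{equation}
with $c=2M_*^{1-k}/((1-k)(2-k))>0$. On $\{\Omega=0\}$ the left side vanishes almost everywhere. Thus \eqref{eq:final} holds for almost every $t$.

Let $\epsilon>0$. Choose $\delta$ with $C\,o(\delta)\le\epsilon$. Next choose an integer $I$ with $C_\delta\mathcal M/I\le\epsilon$. Then choose successively $R_1,L_1,\dots,R_I,L_I\ge1$ so that
\[
 \frac{C_\delta}{R_i}\le\epsilon,\qquad \frac{C_{\delta,R_i}}{L_i}\le\epsilon,\qquad
 L_i\ge\max(r_*,R_i),\qquad \sqrt{R_{i+1}}>2L_i .
\]
The annuli defining $E_{R_i,L_i}$ are disjoint, so $\sum_iE_{R_i,L_i}(t)\le\mathcal M$. For each $T$ there is therefore an index $i$ such that the mean of $C_\delta E_{R_i,L_i}$ over $[0,T]$ is at most $\epsilon$.

Integrate \eqref{eq:final} with these parameters. Since $L_i\ge r_*$, we have $M(t)\ge\int_{B_{r_*}}\rho$. Hence
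\[
 \frac cT\int_0^T\Bigl(\int_{B_{r_*}}\rho\dd x-M_*\Bigr)_+^2\dd t
 \le4\epsilon+\frac2T\max_{i\le I}C_{\delta,R_i} .
\]
Let $T\to\infty$, and then $\epsilon\downarrow0$.
\end{proof}

It remains to insert the two admissible exponents.

\begin{proof}[Proof of Theorem~\ref{thm:boson}]
Take $k=3/5$, so that $M_*=7Z/5$. Apply Proposition~\ref{prop:expel} and Cauchy--Schwarz in time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $Z\ge Z_q$, take $k=1-A_qZ^{-2/9}$. Then $M_*=Z+A_qZ^{7/9}$, and Proposition~\ref{prop:expel} applies. If $1\le Z<Z_q$, use Theorem~\ref{thm:boson} and
\[
 \tfrac75Z\le Z+Z_q^{2/9}Z^{7/9}.
\]
The theorem follows with $C_q=\max(A_q,Z_q^{2/9})$.
\end{proof}

\end{document}
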